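# Partial regularity of needle decompositions and of the optimal map in Monge's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove partial regularity, in every dimension, for Monge's problem with the Euclidean distance as the cost. Suppose that the two densities are Hölder continuous on convex sets and that a hyperplane separates their supports. Then the monotone optimal map is a locally bi-Hölder homeomorphism between open sets of full measure. On an open set that carries the whole transport, the Kantorovich potential is of class $C^{2,\beta}$ and the transport density is Hölder continuous.

We also show that in dimensions $n\ge3$ this fails for continuous densities. Thus the planar continuity theorem of Fragalà, Gelli and Pratelli does not extend to higher dimensions under its own hypotheses.

## 1 Introduction

The *leaves* of a $1$-Lipschitz map $u\colon\mathbb R^n\to\mathbb R^m$ are the maximal sets on which $u$ is an isometry. For $m=1$ they are the transport rays, or needles. The decomposition into needles underlies the solution of Monge's problem [22, 11, 5, 23, 1] and Klartag's localisation theorem [18]; see [3] for a recent extension. Ciosmak [6] studied leaves for general $m$. He proved that the conditional measures on $m$-dimensional leaves inherit the curvature-dimension condition. He also showed that the *mass balance condition*, that an optimal potential balances the data on almost every leaf, fails when $m>1$.

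These results describe the conditional measures one leaf at a time. Their densities are polynomials, with coefficients that depend only measurably on the leaf, and for an arbitrary Lipschitz map nothing more is true. We show that for $m=1$, where mass balance holds, it forces regularity *across* the leaves. This is the regularity question for Monge's original problem.

Let $f,g$ be compactly supported probability densities on $\mathbb R^n$. Monge's problem is to minimise $\int|T(x)-x|f(x)\,dx$ over the maps $T$ that push $f$ forward to $g$. A *Kantorovich potential* is a $1$-Lipschitz function $u$ that maximises $\int u\,(g-f)$. Optimal maps are not unique, but exactly one of them, up to null sets, is non-decreasing along the rays [12]. We denote it by $T$. The *transport density* $\sigma$ is defined by
$$
\int\chi\,\sigma\,dx=\int\!\!\int_0^1\chi\big(x+s(T(x)-x)\big)\,|T(x)-x|\,ds\,f(x)\,dx,\qquad \chi\in C_c(\mathbb R^n).
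$$

For the quadratic cost there is Caffarelli's regularity theory [4], and partial regularity was proved in [13, 17]. De Philippis and Figalli [9] proved partial regularity for general smooth costs whose mixed Hessian is invertible. For the costs $|x-y|^p$ with $p>1$ see [15, 16]. The mixed Hessian of $|x-y|$ is singular everywhere, so none of these results applies to it.

The closest earlier work is that of Fragalà, Gelli and Pratelli [14]. For continuous positive densities on disjoint convex bodies *in the plane*, they proved that $\sigma$ is continuous and that $T$ is continuous away from the ends of the rays. In higher dimensions there are $L^p$ bounds for $\sigma$ [8], and Li, Santambrogio and Wang [19] bounded the eigenvalues of the differentials of approximating maps. Examples in [19, 7, 10] limit the possible smoothness of $T$ and $\sigma$. To our knowledge, for $n\ge3$ no continuity theorem for $T$ or $\sigma$ was known, even on a dense open set.

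Fix $\alpha\in(0,1]$. We call a probability density *admissible* if it equals $\tilde f\,\mathbf 1_\Omega$, where $\Omega$ is a bounded open convex set and $\tilde f\ge0$ is $\alpha$-Hölder on $\mathbb R^n$. The uniform density on a convex body is admissible. So is every compactly supported $\alpha$-Hölder density.

**Theorem 1.** *Let $n\ge2$ and $0<\beta<\min\{\alpha,1/2\}$. Let $f,g$ be admissible densities whose supports have disjoint convex hulls, and let $u$ be a Kantorovich potential.*

1. *There are open sets $W_f\subset\{f>0\}$ and $W_g\subset\{g>0\}$ of full measure such that a representative of $T$ is a homeomorphism from $W_f$ onto $W_g$. Both $T$ and $T^{-1}$ are locally $\beta$-Hölder.*
2. *There is an open set $U$, outside which $\sigma=0$ almost everywhere, such that $u\in C^{2,\beta}_{\rm loc}(U)$ and $0<\sigma\in C^{0,\beta}_{\rm loc}(U)$.*

The proof shows that on $U$ the conditional densities of the Lebesgue measure depend on the needle in a locally Hölder way. The next theorem shows that Hölder continuity of the data cannot be weakened to continuity.

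**Theorem 2.** *For every $n\ge3$ there are two disjoint compact convex cylinders, and densities $f,g$ that are continuous and positive on them, with the following property. Both $T$ and $\sigma$ have discontinuities at interior points of rays, and $T$ has no continuous representative on any open set of full $f$-measure.*

Theorem 1 does not cover overlapping supports, and it does not estimate the dimension of the singular set.

Formally, mass balance is a second-order equation for a surface transversal to the rays, as was known to Monge and Appell [2]. The difficulty is that a ray may end inside the support of $f$ or $g$, where it meets another ray. The equation then involves the lengths of the rays. These are non-local and a priori only semicontinuous, and the collisions that determine them may occur at any scale.

We show that at a point where the potential is touched by a paraboloid, collisions either contribute a constant or are negligible. The equation at such points then suffices for an improvement of flatness. The use of contact sets goes back to Alexandrov, and we follow the spirit of Savin's small perturbation theorem [20]. Controlling the growth of a blow-up at all larger scales is a device used for non-local equations, for instance by Serra [21].

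## 2 Outline of the article

In Section 3 we write mass balance as an equation on the separating hyperplane and state the main step, Proposition 1. In Section 4 we set up its proof by rescaling. In Section 5 we control the ends of the rays and linearise the equation at contact points. In Section 6 we complete the proof of Proposition 1. Theorem 1 is proved in Section 7 and Theorem 2 in Section 8.

## 3 Leaves and mass balance

Put $d=n-1$. We write points of $\mathbb R^n$ as $(z,t)\in\mathbb R^d\times\mathbb R$ and identify $z$ with $(z,0)$. After a similarity, we may assume that
$$
\operatorname{supp}f\subset\{t\le-1\},\qquad \operatorname{supp}g\subset\{t\ge1\}.
$$
Fix $R>1$ such that the closures of the two convex sets in the definition of admissibility lie in $\{|t|<R\}$. These assumptions are preserved if we replace $u(z,t)$ by $-u(z,-t)$ and exchange the reflected densities. We refer to this as *symmetry*.

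A *transport segment* is a segment $[x,y]$ with $x\in\operatorname{supp}f$, $y\in\operatorname{supp}g$ and $u(y)-u(x)=|y-x|$. By Kantorovich duality, every pair in the support of an optimal plan spans a transport segment. Hence every point of either support lies on one.

Let $Z\subset\mathbb R^d$ be the compact set of points at which transport segments cross $\{t=0\}$. Put
$$
\varphi=u(\cdot,0),\qquad \ell(p)=\sqrt{1+|p|^2},\qquad H(p)=D^2\ell(p)>0 .
$$

**Lemma 1.** *At each $z\in Z$ the function $\varphi$ is differentiable. All transport segments through $z$ have the same direction $(p(z),1)$, and $\nabla\varphi(z)=\nabla\ell(p(z))$. The maps $p$ and $\nabla\varphi$ are Lipschitz on $Z$.*

*There is a null set $\mathcal N\subset Z$ such that at each $z\in Z\setminus\mathcal N$ the function $\varphi$ has a second-order Taylor expansion. Its Hessian satisfies $\|D^2\varphi(z)\|\le1$ and is the derivative of $\nabla\varphi|_Z$.*

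*Proof.* Define
$$
\varphi^+(z)=\min_{x\in\operatorname{supp}f}\big(u(x)+|z-x|\big),\qquad \varphi^-(z)=\max_{y\in\operatorname{supp}g}\big(u(y)-|z-y|\big).
$$
Then $\varphi^-\le\varphi\le\varphi^+$, with equality on $Z$. The distance functions in these formulae have Hessians between $0$ and $I$. So $\varphi^+$ is semiconcave and $\varphi^-$ is semiconvex.

At $z\in Z$, the two ends of a transport segment give smooth functions that touch $\varphi$ from above and from below. This gives the formula for $\nabla\varphi(z)$, and also
$$
|\varphi(z')-\varphi(z)-\nabla\varphi(z)\cdot(z'-z)|\le\tfrac12|z'-z|^2\qquad(z'\in\mathbb R^d).
$$
Hence the tangent planes at $z_1,z_2\in Z$ differ by at most $C|z_1-z_2|^2$ on $B(z_1,|z_1-z_2|)$, so $\nabla\varphi$ is Lipschitz on $Z$. Since $p$ is bounded, it is Lipschitz too.

By Alexandrov's theorem, $\varphi^\pm$ and their gradients have the required expansions at almost every point. At density points of $Z$ the two expansions agree. ∎

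For $z\in Z$ put $\Phi(z,t)=(z+tp(z),t)$. For $z\in Z\setminus\mathcal N$ the Jacobian of $\Phi$ is
$$
J(z,t)=\det(I+tS(z)),\qquad S(z)=H(p(z))^{-1/2}D^2\varphi(z)H(p(z))^{-1/2}.
$$

We next describe the ends of the rays. Fix a closed ball $D\subset\mathbb R^d$ that contains $Z$ in its interior. A *jet* is a triple $j=(z,v,p)\in\mathbb R^d\times\mathbb R\times\mathbb R^d$. For $z\in Z$ we write $j(z)=(z,\varphi(z),p(z))$. For $t\neq0$ and $y=(z+tp,t)$ define
$$
E_t(j,z')=|y-z'|-|y-z|+\operatorname{sgn}(t)\big(\varphi(z')-v\big).
$$
With $\zeta=z'-z$ we have
$$
E_t(j,z')=\Lambda_t(p,\zeta)+\operatorname{sgn}(t)\big(\varphi(z')-v-\nabla\ell(p)\cdot\zeta\big),
$$
where
$$
\Lambda_t(p,\zeta)=|t|\big(\ell(p-\zeta/t)-\ell(p)+\nabla\ell(p)\cdot\zeta/t\big).
$$
With $p'=p-\zeta/t$, the derivative of $\Lambda_t$ in $|t|$ is $\ell(p')-\ell(p)-\nabla\ell(p')\cdot(p'-p)$. So $\Lambda_t$ is strictly decreasing in $|t|$ when $\zeta\ne0$. For bounded $p,\zeta$, and for $s,t$ of the same sign with $1/2\le|s|\le|t|\le R$, we have
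$$
\Lambda_s-\Lambda_t\ge c\,|t-s|\,|\zeta|^2, \tag{1}
$$
$$
\Lambda_t=\frac{H(p)(\zeta,\zeta)}{2|t|}+O(|\zeta|^3),\qquad |\nabla_\zeta\Lambda_t|\le C|\zeta|,\qquad |\nabla_p\Lambda_t|\le C|\zeta|^2. \tag{2}
$$

For $z\in Z$ let $b(z)$ be the largest $t\in[1,R]$ such that $E_t(j(z),\cdot)\ge0$ on $D$. Define $a(z)$ in the same way with $E_{-t}$. The value $t=1$ qualifies, because $z$ lies on a transport segment. Both functions are upper semicontinuous. For $z\notin\mathcal N$, Taylor expansion gives
$$
I+tS(z)\ge0\qquad\text{for }-a(z)\le t\le b(z). \tag{3}
$$

**Lemma 2.** *Let $y\in\operatorname{supp}g$. The points at which transport segments ending at $y$ cross $\{t=0\}$ minimise $z'\mapsto\varphi(z')+|y-z'|$, and the minimum is $u(y)$. The map $\Phi$ is injective on $\{z\in Z,\ -a(z)<t<b(z)\}$. After enlarging the null set $\mathcal N$, for all $z\in Z\setminus\mathcal N$,*
$$
m(z):=\int_{-a(z)}^0f(\Phi(z,t))J(z,t)\,dt=\int_0^{b(z)}g(\Phi(z,t))J(z,t)\,dt. \tag{4}
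$$

*Proof.* We have $u(y)\le\varphi(z')+|y-z'|$ for all $z'$, with equality at the crossing points. In particular $y=\Phi(z,t)$ for some $z\in Z$ and $t\le b(z)$.

If $z\in Z$ and $0<t<b(z)$, then strict monotonicity of $\Lambda_t$ shows that $z$ is the only minimiser in $D$ for the point $\Phi(z,t)$. This and symmetry give injectivity.

The graphs of $-a$ and $b$ are null sets, and so are their images under the Lipschitz map $\Phi$. Thus almost every point of either support has a unique crossing point. An optimal plan pairs points with the same crossing point. So the push-forwards of $f$ and $g$ to $Z$ coincide, and the area formula gives (4). ∎

For $-a(z)<t<b(z)$ put
$$
F(z,t)=\int_{-a(z)}^tf(\Phi)J\,ds,\qquad G(z,t)=\int_{-a(z)}^tg(\Phi)J\,ds .
$$
The monotone map and the transport density are then given almost everywhere by
$$
T(\Phi(z,s))=\Phi(z,t)\ \text{ where }G(z,t)=F(z,s),\qquad \sigma\circ\Phi=\ell(p)\,\frac{F-G}{J}. \tag{5}
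$$
The second formula holds because $F-G$ is the mass that passes height $t$ along the ray, and $\ell(p)\,dt$ is arc length.

Call $z_0\in Z\setminus\mathcal N$ *good* if $m(z_0)>0$. The rays through good points carry all the mass.

**Lemma 3.** *Let $z_0$ be good and let $h\in\{f,g\}$. For $(z,p)$ and $(z',p')$ near $(z_0,p(z_0))$,*
$$
\int|h(z+tp,t)-h(z'+tp',t)|\,dt\le C(|z-z'|+|p-p'|)^\alpha .
$$

*Proof.* It suffices to estimate the contribution of $\mathbf 1_\Omega$. The line through $z_0$ meets the open set $\Omega$ at some height $t_0$. So for some $\rho>0$, every nearby line passes at height $t_0$ through the centre of a ball of radius $\rho$ contained in $\Omega$.

Shrink the chord of one such line by the factor $1-\lambda$ towards height $t_0$. By convexity, the shrunken chord has distance at least $\lambda\rho$ from the complement of $\Omega$. For $\lambda=C(|z-z'|+|p-p'|)$, the other line therefore lies in $\Omega$ at all these heights. Exchanging the two lines completes the proof. ∎

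The main step is the following.

**Proposition 1.** *Every good point $z_0$ has a neighbourhood $V\subset Z$ such that $\varphi\in C^{2,\beta}(V)$.*

## 4 Rescaling near a good leaf

Fix a good point $z_0$, and let $Q_0$ be the second-order Taylor polynomial of $\varphi$ at $z_0$. Since $m(z_0)>0$, we may fix $t_+\in(1,b(z_0))$ such that $\Phi(z_0,t_+)$ lies in the open set $\{g>0\}$.

The function $\omega(\rho)=\rho^{-2}\sup_{B(z_0,2\rho)}|\varphi-Q_0|$ is bounded and tends to $0$ as $\rho\to0$. Put
$$
\rho_k=\frac1k,\qquad \eta_k=\max\Big\{\rho_k^\beta,\ \sup_{\rho\ge\rho_k}(\rho_k/\rho)^\beta\omega(\rho)\Big\},\qquad K_k=\eta_k\rho_k^{-\beta}.
$$
Then $\eta_k\to0$ and $K_k\ge1$. Let $x\in B(z_0,\rho_k)$. Call a radius $r$ *flat at $x$* if some polynomial $Q$ of degree at most two satisfies
$$
|\varphi-Q|\le K_kr^{2+\beta}\quad\text{on }B(x,r).
$$
Every $r\ge\rho_k$ is flat at $x$, with $Q=Q_0$. We shall prove the following.

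**Claim.** *For large $k$, for all $x\in B(z_0,\rho_k)$ and all $r=2^{-i}\rho_k$ with $i\ge0$, the radius $r$ is flat at $x$ and $B(x,r)$ meets $Z$.*

The Claim implies Proposition 1. Indeed, $Z$ is closed, so it contains $B(z_0,\rho_k)$, and Campanato's criterion gives the regularity of $\varphi$ on a smaller ball.

Suppose that the Claim is false. Along a subsequence there are then centres $x_k$ and radii $r_k=2^{-i_k}\rho_k$ such that all dyadic radii between $r_k$ and $\rho_k$ are flat at $x_k$, but
$$
r_k/2\text{ is not flat at }x_k,\quad\text{or}\quad B(x_k,r_k)\cap Z=\emptyset. \tag{6}
$$
Let $Q_k$ be the polynomial at radius $r_k$, with $Q_k=Q_0$ if $i_k=0$. The polynomials at radii $\rho$ and $2\rho$ differ by at most $CK_k\rho^\beta\max\{\rho,|z-x_k|\}^2$ at every $z$. Summing over dyadic radii gives, on $\mathbb R^d$,
$$
|\varphi-Q_k|\le CK_k\max\{r_k,|z-x_k|\}^{2+\beta},\qquad |Q_k-Q_0|\le C\eta_k\max\{\rho_k,|z-x_k|\}^2. \tag{7}
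$$
In particular $Q_k\to Q_0$. Moreover, for each $\eta>0$ there is $s>0$ such that, for large $k$,
$$
|\varphi-Q_k|\le\eta|z-x_k|^2\qquad\text{when }r_k\le|z-x_k|\le s. \tag{8}
$$
To see this, use the first bound in (7) at distances below $\rho_k$. At larger distances use the second bound and $\omega$.

From now on we write $r=r_k$ and $\varepsilon=K_kr^\beta$. Then $r^\beta\le\varepsilon\le\eta_k$, so $r^\alpha=o(\varepsilon)$. Define
$$
\psi(w)=\psi_k(w)=\frac{(\varphi-Q_k)(x_k+rw)}{\varepsilon r^2}.
$$
By (7),
$$
|\psi(w)|\le C(1+|w|)^{2+\beta}. \tag{9}
$$

Define $p_k$ by $\nabla\ell(p_k)=\nabla Q_k(x_k)$, and put
$$
j_k=(x_k,Q_k(x_k),p_k),\qquad H_k=H(p_k),\qquad S_k=H_k^{-1/2}D^2Q_k\,H_k^{-1/2}.
$$
Then $j_k\to j(z_0)$ and $S_k\to S(z_0)$. We also write $f_k(t)=f(x_k+tp_k,t)$ and $g_k(t)=g(x_k+tp_k,t)$.

We now separate near collisions from far ones. Fix $\nu$ with $1<\nu<1/(2\beta)$, and put $N=\varepsilon^{-\nu}$ and $\gamma=\varepsilon N^\beta$. Then
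$$
1/N=o(\varepsilon),\qquad \gamma^2=o(\varepsilon),\qquad \varepsilon=o(\gamma). \tag{10}
$$
Call $z'\in D$ *far* if $|z'-x_k|\ge Nr$, and *near* otherwise.

Let $b_k$ be the largest $t\in[1/2,R]$ such that $E_t(j_k,z')\ge0$ for all far $z'$. Let $\tau^+\in(0,\infty]$ be the first positive $t$ at which $I+tS_k$ is singular. Define $a_k$ and $\tau^-$ in the same way with $-t$ in place of $t$. Put
$$
b^*=\min\{b_k,\tau^+\},\qquad a^*=\min\{a_k,\tau^-\}.
$$

**Lemma 4.** *For large $k$ these numbers are well defined. Moreover, $\liminf b^*\ge b(z_0)$ and $\liminf a^*\ge a(z_0)$.*

*Proof.* Fix $t\in[1/2,b(z_0))$. By (1), $E_t(j(z_0),z')\ge c|z'-z_0|^2$ on $D$. Hence $I+tS(z_0)>0$, and $I+tS_k\ge cI$ for large $k$. In particular $\tau^+>t$.

By (2) and (8), there is $s>0$ such that $E_t(j_k,z')\ge0$ for $r\le|z'-x_k|\le s$ and large $k$. For $|z'-x_k|\ge s$ the same inequality holds by continuity. So $b_k\ge t$. The statement about $a^*$ follows by symmetry. ∎

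Finally, define
$$
\mathsf h_k=\int_{-a^*}^{b^*}t\,(g_k-f_k)\operatorname{adj}(I+tS_k)\,dt,\qquad \kappa_k=\frac1\varepsilon\int_{-a^*}^{b^*}(f_k-g_k)\det(I+tS_k)\,dt,
$$
where $\operatorname{adj}$ denotes the adjugate matrix. The first integrand is positive semidefinite, since $t(g_k-f_k)\ge0$. On a fixed interval around $t_+$ it is uniformly positive definite. Hence
$$
cI\le\mathsf h_k\le CI. \tag{11}
$$

## 5 Linearisation at contact points

We call $w$ a *lower $M$-contact point* if $|w|\le M$ and there is $\xi$ with $|\xi|\le M$ such that
$$
\psi(w')\ge\psi(w)+\xi\cdot(w'-w)-M(1+|w'|)^\beta|w'-w|^2\qquad(w'\in\mathbb R^d). \tag{12}
$$
*Upper* contact points are the lower contact points of $-\psi$.

In this section $M$ is fixed and $k$ is large. Constants may depend on $M$ but not on $k$, and the terms $o(\cdot)$ are uniform over contact points.

**Lemma 5.** *Let $w$ be a lower $M$-contact point and let $z=x_k+rw$. Then $z\in Z$, $|p(z)-p_k|\le Cr$ and*
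$$
b(z)\ge\theta:=\min\{b_k-C/N,\ \tau^+-C\gamma\},\qquad a(z)\le a_k+C/N.
$$

*Proof.* Define $p$ by $\nabla\ell(p)=\nabla Q_k(z)+\varepsilon r\xi$, and let $j=(z,\varphi(z),p)$. Then $|p-p_k|\le Cr$.

*Far points.* Let $z'$ be far, and put $\rho=|z'-x_k|$. The affine functions determined by $j$ and $j_k$ differ by $O(r^2)$ at $z$, and their slopes differ by $O(r)$. With (2), this gives
$$
|E_t(j,z')-E_t(j_k,z')|\le Cr\rho\le C\rho^2/N\qquad(1/2\le|t|\le R). \tag{13}
$$
By (1), it follows that $E_t(j,z')>0$ for $1/2\le t\le b_k-C/N$.

*Near points.* Let $z'\ne z$ be near, and put $\zeta=z'-z$. By (12),
$$
\varphi(z')-\varphi(z)-\nabla\ell(p)\cdot\zeta\ge\tfrac12D^2Q_k(\zeta,\zeta)-C\gamma|\zeta|^2.
$$
Also $r+|\zeta|\le C\min\{1,Nr\}\le C(Nr)^\beta\le C\gamma$. So (2) gives, for $1/2\le t\le R$,
$$
E_t(j,z')\ge\tfrac12\big(D^2Q_k+H_k/t\big)(\zeta,\zeta)-C\gamma|\zeta|^2.
$$
This is positive if $t\le\tau^+-C\gamma$, with a larger constant $C$.

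*Conclusion.* For $1/2\le t\le\theta$ and $y=(z+tp,t)$, we have shown that $z$ is the unique minimiser of $\varphi(z')+|y-z'|$ in $D$. By Lemma 4 we may take $t=t_+$, and then $y\in\{g>0\}$. By Lemma 2, a transport segment ending at $y$ crosses the hyperplane at $z$. Hence $z\in Z$, $p(z)=p$ and $b(z)\ge\theta$.

It remains to bound $a(z)$. We may assume that $s=a_k+1/N\le R$. By the definition of $a_k$, there is a far $z'$ with $E_{-s}(j_k,z')<0$. By (1) and (13), $E_{-s'}(j,z')<0$ whenever $s+C/N\le s'\le R$. Thus $a(z)\le a_k+C/N$. ∎

We shall obtain contact points as follows. For $L\ge1$, $\lambda>0$ and $y\in B(0,L)$ put
$$
\psi_-(y)=\min_{|w|\le4L}\Big(\psi(w)+\frac\lambda2|w-y|^2\Big). \tag{14}
$$
By (9), every minimiser satisfies $|w-y|\le C_L\lambda^{-1/2}$. Let $\lambda$ be so large that this bound is less than $1$. By (9) again, every minimiser is then a lower $M$-contact point, with $M$ depending only on $L$ and $\lambda$. By Lemma 5 it corresponds to a point of $Z$, so $\psi$ is differentiable there and
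$$
y=w+\nabla\psi(w)/\lambda. \tag{15}
$$
For each fixed $k$, the right-hand side is Lipschitz on the rescaled set $Z$, by Lemma 1. Hence, for almost every $y$, no minimiser corresponds to a point of $\mathcal N$.

**Lemma 6.** *Along a subsequence there are a positive definite matrix $\mathsf a$ and a number $\kappa$ with the following property for every $M$. If $w$ is a lower $M$-contact point and $x_k+rw\notin\mathcal N$, then*
$$
\operatorname{tr}\big(\mathsf a\,D^2\psi(w)\big)\le\kappa+o(1).
$$
*At upper contact points with $x_k+rw\notin\mathcal N$, the same trace is at least $\kappa-o(1)$.*

*Proof.* Let $z=x_k+rw$. By (12), $D^2\psi(w)\ge-CI$. Write $S(z)=S_k+\varepsilon X$. Since $D^2\varphi$ is bounded and $|p(z)-p_k|=o(\varepsilon)$,
$$
X=H_k^{-1/2}D^2\psi(w)H_k^{-1/2}+o(1).
$$
Fix $M'\ge1$. Let $Y$ be obtained from $X$ by lowering to $M'$ the eigenvalues that exceed $M'$. Then $Y\le X$ and $-C_1I\le Y\le M'I$, where $C_1$ does not depend on $M'$. The remaining constants may depend on $M'$. Put
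$$
P(t)=\det\big(I+t(S_k+\varepsilon Y)\big).
$$
For $|t|\le R$ we have
$$
|P(t)|\le C(|t-\tau^+|+\varepsilon),\qquad |P(t)|\le C(|t+\tau^-|+\varepsilon). \tag{16}
$$

*The forward integral.* For $0\le t\le\theta$ we have $I+tS_k\ge c\gamma I$. By (10),
$$
I+tS(z)\ge I+t(S_k+\varepsilon Y)\ge0,
$$
so $J(z,t)\ge P(t)\ge0$. By (4) and Lemmas 3 and 5,
$$
m(z)\ge\int_0^\theta g_kP\,dt-Cr^\alpha\ge\int_0^{b^*}g_kP\,dt-o(\varepsilon).
$$
For the last step, note that $[\theta,b^*]$ is covered by $[b_k-C/N,b_k]$ and $[\tau^+-C\gamma,\tau^+]$. By (16), these contribute $O(1/N)$ and $O(\gamma^2)$. Both are $o(\varepsilon)$ by (10).

*The backward integral.* For $0\le s\le a(z)$, inequality (3) gives
$$
0\le I-sS(z)\le I-s(S_k+\varepsilon Y).
$$
Hence $J(z,-s)\le P(-s)$ and $a(z)\le\tau^-+C\varepsilon$. Therefore
$$
m(z)\le\int_{-a(z)}^0f_kP\,dt+Cr^\alpha\le\int_{-a^*}^0f_kP\,dt+o(\varepsilon).
$$
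We justify the last step in two cases.

- If $a(z)>a^*$, then $[a^*,a(z)]$ lies in $[a_k,a_k+C/N]$ or in $[\tau^-,\tau^-+C\varepsilon]$. By (16), it contributes $O(1/N+\varepsilon^2)$.
- If $a(z)\le a^*$, then $P(-s)\ge0$ for $s\in[a(z),a^*]$, except possibly on $[\tau^--C\varepsilon,\tau^-]$. There $|P(-s)|\le C\varepsilon$.

*Linearisation.* Combining the two bounds gives $\int_{-a^*}^{b^*}(g_k-f_k)P\,dt\le o(\varepsilon)$. Since
$$
P(t)=\det(I+tS_k)+\varepsilon t\operatorname{tr}\big(\operatorname{adj}(I+tS_k)Y\big)+O(\varepsilon^2),
$$
we obtain
$$
\operatorname{tr}(\mathsf h_kY)\le\kappa_k+o(1). \tag{17}
$$

Apply (14) with $L=1$ and a fixed large $\lambda$. This provides contact points that do not correspond to points of $\mathcal N$, so (17) shows that $\kappa_k$ is bounded below. Symmetry preserves $\mathsf h_k$ and changes the signs of $\psi$ and $\kappa_k$. So $\kappa_k$ is bounded above as well.

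Now (11), (17) and $Y\ge-C_1I$ bound $Y$ from above, for large $k$, by a constant that does not depend on $M'$. If $M'$ exceeds this constant, then $Y=X$, and $X$ is bounded. Pass to a subsequence along which $\kappa_k\to\kappa$ and $H_k^{-1/2}\mathsf h_kH_k^{-1/2}\to\mathsf a$. Then (17) is the first assertion. The second follows by symmetry. ∎

## 6 Harmonic approximation

**Lemma 7.** *Along the subsequence of Lemma 6, on every bounded set, the uniform distance from $\psi_k$ to the polynomials of degree at most two tends to zero.*

*Proof.* A linear change of the variable $w$ affects only the constants in (9) and (12). So we may assume that $\mathsf a=I$.

Fix $L$ and a large $\lambda$, and let $B=B(0,L)$. Define $\psi_-$ by (14), and put
$$
\psi_+(y)=\max_{|w|\le4L}\Big(\psi(w)-\frac\lambda2|w-y|^2\Big).
$$
Then $\psi_-\le\psi\le\psi_+$ on $B$. Below, $C_L$ does not depend on $\lambda$ or $k$, and $o(1)$ refers to $k\to\infty$.

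The function $\psi_-$ is semiconcave. For almost every $y$ it is twice differentiable at $y$, and the minimiser $w=w(y)$ is unique and does not correspond to a point of $\mathcal N$. For small $e$,
$$
\psi_-(y+e)\le\psi(w+e)+\frac\lambda2|w-y|^2,
$$
with equality at $e=0$. Hence $D^2\psi_-(y)\le D^2\psi(w)$. The singular part of the Hessian of a semiconcave function is non-positive. So Lemma 6 and symmetry give, in the sense of distributions on $B$,
$$
\Delta\psi_-\le\kappa+o(1),\qquad \Delta\psi_+\ge\kappa-o(1). \tag{18}
$$

We next show that $\psi_-$ and $\psi_+$ are close. At minimisers that do not correspond to points of $\mathcal N$, we have $I+D^2\psi/\lambda\ge0$. By the arithmetic-geometric mean inequality and Lemma 6, the Jacobian of the map (15) at such points is at most
$$
\Big(1+\frac{|\kappa|+1}{d\lambda}\Big)^d\le1+C/\lambda .
$$
Let $\mu$ be the push-forward of the Lebesgue measure on $B$ under $y\mapsto w(y)$. By the area formula, $\mu$ has density at most $1+C/\lambda$. It has total mass $|B|$ and is supported in $B(0,L+C_L\lambda^{-1/2})$. So it differs from the Lebesgue measure on $B$ by at most $C_L\lambda^{-1/2}$ in total variation. Hence
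$$
\int_B\psi_-\ge\int\psi\,d\mu\ge\int_B\psi-C_L\lambda^{-1/2}.
$$
With the symmetric estimate, this gives $\int_B(\psi_+-\psi_-)\le C_L\lambda^{-1/2}$.

By (18), $\Delta(\psi_+-\psi_-)\ge-o(1)$. The mean value inequality now yields
$$
0\le\psi_+-\psi_-\le C_L\lambda^{-1/2}+o(1)\qquad\text{on }B(0,L/2).
$$
Let $v$ solve $\Delta v=\kappa$ in $B(0,L/2)$, with $v=\psi_-$ on the boundary. By (18) and the maximum principle,
$$
v-o(1)\le\psi_-\le\psi\le\psi_+\le v+C_L\lambda^{-1/2}+o(1).
$$
For large $\lambda$ and $k$, (9) gives $|v|\le CL^{2+\beta}$. The function $v-\kappa|w|^2/(2d)$ is harmonic, so $|D^3v|\le CL^{\beta-1}$ on $B(0,L/4)$. Approximate $v$ by its second-order Taylor polynomial at the origin. The lemma follows by choosing first $L$, then $\lambda$, and then $k$ large. ∎

*Proof of Proposition 1.* By Lemma 7, on $B(x_k,r/2)$ the function $\varphi$ is within $o(\varepsilon r^2)=o(K_kr^{2+\beta})$ of a polynomial of degree at most two. So $r/2$ is flat at $x_k$ for large $k$. By Lemma 5, a minimiser in (14) for $y=0$ gives a point of $Z$ in $B(x_k,r)$. This contradicts (6), and so proves the Claim and the proposition. ∎

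## 7 Regularity of the map and of the transport density

**Lemma 8.** *The functions $a$ and $b$ are $\beta$-Hölder near every good point.*

*Proof.* By Proposition 1, $\varphi\in C^{2,\beta}(B(z_0,3s))$ and $B(z_0,3s)\subset Z$ for some $s>0$. Let $z_1,z_2\in B(z_0,s/4)$, let $\delta=|z_1-z_2|$, and let $1\le t\le R$.

For $|\zeta|\le s$, Taylor's formula and (2) give
$$
|E_t(j(z_1),z_1+\zeta)-E_t(j(z_2),z_2+\zeta)|\le C\delta^\beta|\zeta|^2 .
$$
For $z'\in D$ with $|z'-z_2|\ge s$ we have $|z'-z_1|\ge s/2$ and
$$
|E_t(j(z_1),z')-E_t(j(z_2),z')|\le C\delta .
$$
By (1), these bounds imply $b(z_2)\ge b(z_1)-C\delta^\beta$. We may exchange $z_1$ and $z_2$, and symmetry gives the same estimate for $a$. ∎

*Proof of Theorem 1.* Around each good point choose a ball on which Proposition 1 and Lemmas 3 and 8 apply. Let $\mathcal V\subset Z$ be the union of these balls. On $\mathcal V$ the map $p$ is locally of class $C^{1,\beta}$, and $S,a,b$ are locally $\beta$-Hölder. By continuity, (3) and (4) hold at every point of $\mathcal V$.

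The set
$$
\mathcal O=\{(z,t): z\in\mathcal V,\ -a(z)<t<b(z)\}
$$
is open, and $J>0$ on $\mathcal O$ by (3). By Lemma 2, $\Phi$ is a diffeomorphism, locally of class $C^{1,\beta}$, from $\mathcal O$ onto an open set of full measure for both $f$ and $g$. By Lemma 3, $F$ and $G$ are locally $\beta$-Hölder on $\mathcal O$.

Let $U=\Phi(\{(z,t)\in\mathcal O: F>G\})$. This set is open. By (5), $\sigma$ vanishes almost everywhere outside $U$, and it is positive and locally $\beta$-Hölder on $U$. By Lemma 2 and (4), each point $\Phi(z,t)\in U$ is an interior point of a transport segment. Therefore
$$
\nabla u(\Phi(z,t))=\frac{(p(z),1)}{\ell(p(z))}.
$$
So $\nabla u\in C^{1,\beta}_{\rm loc}(U)$, which proves part 2.

Now consider the triples $(z,s,t)$ such that
$$
(z,s),(z,t)\in\mathcal O,\qquad f(\Phi(z,s))>0,\qquad g(\Phi(z,t))>0,\qquad F(z,s)=G(z,t).
$$
Let $W_f$ and $W_g$ be the sets of the corresponding points $\Phi(z,s)$ and $\Phi(z,t)$. The sets $\{f>0\}$ and $\{g>0\}$ are open, and $f,g$ are continuous on them. So near such a triple, $\partial_sF$ and $\partial_tG$ are bounded below by a positive constant.

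Since $F$ and $G$ are non-decreasing in the height, the equation $F(z,s)=G(z,t)$ determines $t$ uniquely as a $\beta$-Hölder function on a neighbourhood of $(z,s)$. In the same way it determines $s$ as a $\beta$-Hölder function of $(z,t)$. Hence $W_f$ and $W_g$ are open, and (5) defines a locally bi-Hölder homeomorphism between them. They have full measure because $T$ pushes $f$ forward to $g$. This proves part 1. ∎

**Remark.** Suppose that $\tilde f$, $\tilde g$ and the boundaries of the two convex sets are smooth. Let $z$ be a good point whose line meets the supports only at heights in $(-a(z),b(z))$. Near $z$, equation (4) then reads
$$
\int_{\mathbb R}(g-f)(z+tp,t)\det\big(I+tH(p)^{-1}D^2\varphi\big)\,dt=0,\qquad \nabla\ell(p)=\nabla\varphi .
$$
This equation is local and smooth, and it is elliptic as in (11). By Schauder theory, $\varphi$ is smooth near $z$. Hence $T$ is smooth in $W_f$ near this ray.

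## 8 Counterexample

*Proof of Theorem 2.* Here $d\ge2$. Let $\chi$ be a smooth function on $(0,\infty)$ that vanishes on $[1/2,\infty)$ and equals $\sin\log\log(1/s)$ for small $s$. Put $\varphi_0(z)=z^1z^2\chi(|z|)$, where $z^1,z^2$ are the first two coordinates. Then $\varphi_0\in C^{1,1}$ and
$$
D^2\varphi_0(z)=\chi(|z|)\,(e_1\otimes e_2+e_2\otimes e_1)+o(1)\qquad\text{as }z\to0 .
$$

Choose a compact nowhere dense set $\mathcal C\subset B(0,1/2)$ of positive measure. Choose disjoint balls $B(z_i,s_i)\subset B(0,1)\setminus\mathcal C$, with $s_i\to0$, such that the set of accumulation points of the centres is $\mathcal C$. For small $\delta>0$ put $\delta_i=\delta/i$ and
$$
\varphi(z)=\sum_{i\ge1}\delta_is_i^2\,\varphi_0\big((z-z_i)/s_i\big).
$$
The $C^{1,1}$ norm of $\varphi$ is $O(\delta)$. Since $\delta_i\to0$, the function $\varphi$ is of class $C^2$ away from the points $z_i$, and its Hessian tends to $0$ at $\mathcal C$.

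Define $p,\Phi,S,J$ from $\varphi$ as in Section 3. For small $\delta$, the map $\Phi$ is a homeomorphism of $\overline{B(0,1)}\times[-2,2]$ onto itself. Define
$$
u(y)=\inf_{z'}\big(\varphi(z')+|y-z'|\big)\ \text{ for }t\ge0,\qquad u(y)=\sup_{z'}\big(\varphi(z')-|y-z'|\big)\ \text{ for }t\le0,
$$
where $t$ is the height of $y$. This function is $1$-Lipschitz. For $0<|t|\le2$ we have $\Lambda_t(p,\zeta)\ge c\min\{|\zeta|,|\zeta|^2\}$. So for small $\delta$ we have $E_t(j(z),\cdot)\ge0$, and
$$
u(\Phi(z,t))=\varphi(z)+t\,\ell(p(z)).
$$

Let $f$ be the uniform probability density on $B(0,1)\times(-2,-1)$, with value $f_0$. On $B(0,1)\times(1,2)$ define
$$
g(\Phi(z,t))=f_0\,q(z),\qquad q(z)=\frac{\int_{-2}^{-1}J(z,s)\,ds}{\int_1^2J(z,s)\,ds}.
$$
As $z\to z_i$,
$$
J(z,t)=1-\delta_i^2\,\chi\big(|z-z_i|/s_i\big)^2\,t^2+o(1). \tag{19}
$$
The main term is even in $t$, so $q(z)\to1$. Thus $q$ extends to a continuous positive function, and $g$ is continuous and positive on its closed cylinder. Mass balance holds on almost every ray. So $u$ is a Kantorovich potential, and $T$ and $\sigma$ are given by (5). In particular they are continuous off the lines $\{z_i\}\times\mathbb R$.

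Fix $i$ and $s\in(-2,-1)$, and let $z\to z_i$. By (19), the height of $T(\Phi(z,s))$ tends to $s+3$ along points where $\chi=0$. Along points where $\chi=1$, the limiting Jacobian is strictly decreasing in $|t|$, so the limiting height is strictly less than $s+3$. Therefore no representative of $T$ is continuous at $(z_i,s)$.

Likewise, $\sigma(z,0)=\ell(p(z))f_0\int_{-2}^{-1}J\,dt$ has no limit as $z\to z_i$. All these points are interior points of rays. Finally, an open set on which $T$ has a continuous representative must avoid all the segments $\{z_i\}\times(-2,-1)$. It therefore avoids $\mathcal C\times(-2,-1)$, which has positive $f$-measure. ∎
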